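\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\gr}{\mathrm{gr}\,}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] #1 \end{enumerate}}

\begin{document}

\title[On Banach principal series representations]{On Banach principal series representations\\ of reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a reductive group over a finite extension of $\Q_p$, and let $\sigma$ be a finite dimensional, absolutely irreducible $p$-adic representation of a Levi subgroup. We prove that the continuous parabolic induction of $\sigma$ is topologically irreducible, unless the induction to some larger parabolic subgroup has a finite dimensional subrepresentation. For the principal series of a quasi-split group this is a condition on the simple coroots only. It implies Schneider's irreducibility conjecture.

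The proof controls intertwining operators by their action on a rank one module of Whittaker functionals, and combines that with a count of multiplicities in Iwasawa modules. It also restricts the canonical dimensions of all closed subquotients.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $F$ and $C$ be finite extensions of $\Q_p$, and let $G=\mc G(F)$ be a connected reductive group. The $p$-adic Langlands program is concerned with admissible representations of $G$ on $C$-Banach spaces \cite{ScTe1}. The first examples come from parabolic induction. For a parabolic subgroup $P=MN$ and a finite dimensional continuous $M$-representation $\sigma$ over $C$, the space
\[
I_P^G(\sigma)=\{f:G\to\sigma \text{ continuous} : f(mng)=\sigma(m)f(g)\}
\]
is an admissible Banach representation under right translation. We call it irreducible if it has no closed subrepresentations other than $0$ and itself, and absolutely irreducible if that persists over all finite extensions of $C$.

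There is one obvious source of reducibility. If $Q\supsetneq P$ is parabolic and $I_P^Q(\sigma)$ contains a finite dimensional subrepresentation $\Sigma\neq0$, then $I_Q^G(\Sigma)$ is a proper closed subrepresentation of $I_P^G(\sigma)$. Our main result says that there are no others.

\begin{thmintro}\label{thm:A} \textup{[see Theorem \ref{thm:main}]}\\
Let $\sigma$ be absolutely irreducible. The following are equivalent:
\begin{enumerate}[\textup{(}i\textup{)}]
\item $I_P^G(\sigma)$ is absolutely irreducible;
\item there is no parabolic subgroup $Q\supsetneq P$ such that $I_P^Q(\sigma)$ has a nonzero finite dimensional subrepresentation.
\end{enumerate}
\end{thmintro}

We do not assume that $\sigma$ is unitary, and there are no restrictions on $p$.

Suppose that $G$ is quasi-split, with Borel subgroup $B=TU$. A simple relative root $\alpha$ gives a homomorphism to $G$ from $SL_2(F_\alpha)$, or from a group $SU_3$ that splits over $F_\alpha$. Its restriction to the matrices $\mathrm{diag}(t,t^{-1})$, respectively $\mathrm{diag}(t,\bar t/t,\bar t^{-1})$, is a map $\alpha^\vee:F_\alpha^\times\to T$.

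\begin{thmintro}\label{thm:B} \textup{[see Corollary \ref{cor:qs}]}\\
Let $G$ be quasi-split and let $\chi:T\to C^\times$ be a continuous character. Then $I_B^G(\chi)$ fails to be absolutely irreducible if and only if, for some simple root $\alpha$,
\[
\chi(\alpha^\vee(t))=\prod\nolimits_{\kappa:F_\alpha\to\overline C}\kappa(t)^{-m_\kappa}\qquad\text{with all } m_\kappa\in\Z_{\geq0}.
\]
\end{thmintro}

Let $G$ be split, semisimple and simply connected, and let $\eta$ be half the sum of the positive roots. Schneider \cite[Conjecture 2.5]{Sch} predicted that $I_B^G(\chi)$ is irreducible if none of the characters $(\chi^{-1}\eta)\circ\alpha^\vee$ with $\alpha>0$ equals $t\mapsto t^m$ with $m\geq1$. Theorem \ref{thm:B} proves this for $F=\Q_p$, and for any $F$ when $\chi$ is locally $F$-analytic. For other $\chi$ it shows how the embeddings of $F$ must be taken into account. In all cases only the simple roots matter.

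We recall what was known before.
\begin{itemize}
\item For $GL_2(\Q_p)$ the criterion goes back to Schneider and Teitelbaum \cite{ScTe1,Sch}.
\item Frommer \cite{Fro} and Orlik--Strauch \cite{OrSt1} studied locally analytic principal series. Their results give irreducibility when the associated Verma module is simple.
\item Ban and Hundley \cite{BaHu} treated split groups, for $|\chi|$ in a certain cone.
\item The strongest results that we know are due to Abe and Herzig \cite{AbHe1}. They found an optimal criterion for unitary inducing representations, reduced the general problem to smooth inducing representations, and proved a variant of Schneider's conjecture for $GL_n(F)$ and, under stronger conditions, for split groups. In \cite{AbHe2} they obtained Theorem \ref{thm:B} for $GL_n(F)$ with $n\leq3$.
\end{itemize}
To our knowledge Theorem \ref{thm:B} was open already for $GL_4(\Q_p)$. The difficulty is visible when $\chi$ is smooth. Then the smooth principal series is often reducible because of non-simple roots or R-groups, and one has to show that all its nonzero subrepresentations are dense. In \cite{AbHe1} density is derived from genericity, but these subrepresentations need not be generic.

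We now describe the proof, together with the layout of the paper. In Section \ref{sec:Iw} we pass from a module $E$ over an Iwasawa algebra to a sequence of modules $E_n$ over completions $R_n$ of $U(\mf g)$. If $E$ has dimension $d$, then $E_n$ has $O(p^{nd})$ constituents of dimension $d$. This refines a comparison of dimensions by Ardakov and Wadsley \cite{ArWa}. For the dual of $I_P^G(\sigma)$, the constituents are translates $g\hat L$ of completed simple highest weight modules (Section \ref{sec:hw}). Here $g$ runs through a special maximal compact subgroup $G_0$, with congruence subgroups $K_n$.

To decide which translates are isomorphic, we use an argument that resembles one in Solleveld's work on smooth principal series \cite[\S 2]{Sol}. There the Gelfand--Graev representation yields a free module of rank one over the ring of functions on a Bernstein torus. An intertwining operator acts on its generator by a function, and the absence of poles pins the operator down. In Section \ref{sec:Wh} we work with a disc of Whittaker characters in place of the torus. An intertwining operator now acts on the generator by an exponential, which has to converge on that disc. Let $P_L$ be the largest parabolic subgroup whose Lie algebra acts locally finitely on $L$.

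\begin{thmintro}\label{thm:C} \textup{[see Theorem \ref{thm:local}]}\\
There exists $c$ such that, for all large $n$, an isomorphism of $R_n$-modules $g\hat L'\cong\hat L$ forces $L'\cong L$ and $g\in K_{n-c}P_L$.
\end{thmintro}

Non-isomorphism of such translates is also the key step in the irreducibility theorems of \cite{OrSt1,OrSt2}, where it is proved by estimates in enveloping algebras. We need the precise rate in Theorem \ref{thm:C}: it says that $\hat L$ has at least a constant times $p^{n\dim G/P_L}$ inequivalent translates. In Section \ref{sec:dim} we compare that with the upper bound $O(p^{nd})$. One consequence is:

\begin{thmintro}\label{thm:D} \textup{[see Proposition \ref{prop:count}]}\\
The canonical dimension of any nonzero closed subquotient of $I_P^G(\sigma)$ equals $\dim_{\Q_p}G/Q$ for some parabolic subgroup $Q\supset P$.
\end{thmintro}

The same comparison shows that the constituents of maximal dimension have multiplicities bounded independently of $n$. In Section \ref{sec:irr} that bound produces the finite dimensional representation in Theorem \ref{thm:A}.

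Two related problems are not addressed here.
\begin{itemize}
\item We do not determine the composition factors of $I_P^G(\sigma)$ in the reducible case.
\item We do not treat infinite dimensional Banach representations $\sigma$.
\end{itemize}

\section{Completions of Iwasawa modules}
\label{sec:Iw}

By restriction of scalars we may and will assume that $F=\Q_p$. We enlarge $C$ so that it splits $\mc G$. Let $\mf o$, $\varpi$ and $k$ be its ring of integers, a uniformizer and its residue field. We write $\mf g=\Lie(G)\otimes C$, and likewise for subgroups. Statements involving $n$ are meant for all sufficiently large $n$, and constants never depend on $n$.

Fix a maximal split torus $S$ in $M$ and a special vertex in its apartment. The stabilizer $G_0$ of that vertex is compact, and $G=PG_0$. The Lie algebra of the associated parahoric group scheme is a $G_0$-stable lattice in $\Lie(G)$, with a basis of $S$-weight vectors. Let $\mf k$ be its multiple by a large power of $p$. Then $[\mf k,\mf k]\subset p^2\mf k$, and the groups $K_n=\exp(p^n\mf k)$ are uniform, open and normal in $G_0$. We put $K=K_0$ and
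\[
\Lambda^\circ=\mf o[[K]],\qquad \Lambda=\Lambda(K)=\Lambda^\circ[1/p].
\]
The dual $\Pi^*$ of an admissible Banach representation $\Pi$ is a finitely generated module over the Noetherian ring $\Lambda$. Closed subrepresentations of $\Pi$ correspond, by taking annihilators, to $G$-stable submodules of $\Pi^*$ \cite[Theorem 3.5]{ScTe1}.

Let $Z_1,\dots,Z_r$ be a basis of $\mf k$ consisting of $S$-weight vectors, and put $b_j=\exp(Z_j)-1\in\Lambda^\circ$. Take $s=1$ if $p$ is odd and $s=3/2$ if $p=2$. Let $D_n$ be the completion of $\Lambda$ for the norm
\[
\Big\|\sum\nolimits_\beta c_\beta b^\beta\Big\|=\sup\nolimits_\beta|c_\beta|\,p^{-s|\beta|/p^n}.
\]
By \cite[\S 4, in particular Theorem 4.5 and Proposition 4.7]{ScTe2}, this norm is multiplicative and independent of the ordered basis, $D_n$ is Noetherian and flat over $\Lambda$, and
\[
\gr D_n=(\gr C)[X_1,\dots,X_r],\qquad \gr C=k[\pi^{\pm1}].
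\]
Here $X_j$ and $\pi$ are the symbols of $b_j$ and $\varpi$.

Since $1/(p-1)<s<p/(p-1)$, the series $Z_j=\log(1+b_j)$ has a unique largest term, namely $\pm p^{-n}b_j^{p^n}$. Let $R_n$ be the closure of $U(\mf g)$ in $D_n$. It follows that the ordered monomials $Z^\beta$ form an orthogonal basis of $R_n$, and that
\begin{equation}\label{eq:Rn}
\|Z_j\|=p^{n-s},\qquad \gr R_n=(\gr C)[X_1^{p^n},\dots,X_r^{p^n}].
\end{equation}
Moreover the $b^\beta$ with all $\beta_j<p^n$ form an $R_n$-basis of $D_n$. The series $\exp(p^nZ_j)$ converges in $R_n$, so $R_n$ is also the closure of $\Lambda(K_n)$. This description is well known, see \cite{Fro,Schm}. We obtain an exact functor on finitely generated $\Lambda$-modules:
\[
E\mapsto E_n:=R_n\otimes_{\Lambda(K_n)}E=D_n\otimes_\Lambda E .
\]
Replacing $K$ by some $K_j$ only renumbers the $R_n$. Finitely generated $R_n$-modules are Banach spaces in which all submodules are closed \cite[Proposition 2.1]{ScTe2}.

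Let $A$ be a nonzero finitely generated $R_n$-module with a good filtration. The support of $\gr A$ in the spectrum of $\gr R_n$, and the lengths of $\gr A$ at the generic points of that support, do not depend on the filtration \cite[Chapter III]{LiOy}. Let $d(A)+1$ be the dimension of the support; the extra $1$ accounts for $\gr C$. For $d\geq d(A)$, let $\ell_d(A)$ be the sum of the lengths along the components of dimension $d+1$. Then $\ell_d$ is additive in exact sequences, and $\ell_d(A)\geq1$ if and only if $d(A)=d$.

Now let $E=\Lambda^m/J$ be nonzero. Put $J^\circ=J\cap(\Lambda^\circ)^m$ and let $\bar J\subset k[[K]]^m$ be its reduction. For the filtration by powers of the maximal ideal we have $\gr k[[K]]=k[X]$. The Krull dimension $d(E)$ of $k[X]^m/\gr\bar J$ is the canonical dimension of $E$. It depends neither on the presentation nor on the choice of a uniform open subgroup $K$, see \cite{ArWa} and \cite[\S 2]{EmPa}.

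\begin{lem}\label{lem:growth}
Put $d=d(E)$. There exists $e\geq1$ such that $d(E_n)=d$ and $\ell_d(E_n)=e\,p^{nd}$ for all large $n$.
\end{lem}
\begin{proof}
Choose $f_1,\dots,f_t\in J^\circ$ such that the symbols of their reductions generate $\gr\bar J$. For large $n$, terms with coefficients in $\varpi\mf o$ do not contribute to the symbol of $f_i$ in $D_n^m$, so that symbol equals the symbol of $\bar f_i$. Let $\mc S$ be a set of monomial vectors that spans a complement to $\gr\bar J$ in $k[X]^m$. For the norm of $D_n$ we have
\[
\gr(\Lambda^\circ)^m=k[\pi,X]^m=(\gr\bar J)[\pi]\oplus k[\pi]\mc S .
\]
By successive approximation, any $f\in(\Lambda^\circ)^m$ can be written as $\sum_iq_if_i+f'$, where $q_i\in\Lambda^\circ$, $\|q_if_i\|\leq\|f\|$, and $f'$ involves only the monomials in the $b_j$ that correspond to $\mc S$.

Suppose that $f\in J^\circ$. If $f'\neq0$, we divide it by the largest possible power of $\varpi$ and reduce modulo $\varpi$. That gives a nonzero element of $\bar J$ whose symbol lies in the span of $\mc S$, which is impossible. So $f'=0$, and the symbol of $f$ lies in $(\gr\bar J)[\pi]$. As $J$ is dense in $D_nJ$, we conclude that
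\[
\gr E_n=\gr C\otimes_k\big(k[X]^m/\gr\bar J\big).
\]
Let $e$ be the sum of the generic lengths of $k[X]^m/\gr\bar J$ along the $d$-dimensional components of its support. By \eqref{eq:Rn} we must regard this as a module over $k[X_1^{p^n},\dots,X_r^{p^n}]$. That preserves dimensions. It multiplies each of these lengths by $p^{nd}$, the degree of a function field of transcendence degree $d$ over its subfield of $p^n$-th powers.
\end{proof}

\section{Completed highest weight modules}
\label{sec:hw}

Let $\bar N$ be the unipotent radical of the parabolic subgroup opposite to $P$. Choose a split Cartan subalgebra $\mf t\subset\mf m$ and a Borel subalgebra $\mf b=\mf t\oplus\mf u\subset\mf p$ over $C$, with opposite nilradical $\bar{\mf u}\supset\bar{\mf n}$. Let $h\in\mf t$ be the derivative of a cocharacter of $S$ that is central in $M$ and positive on the roots of $N$.

Let $\phi$ be a finite dimensional $\mf m$-module on which the centre of $\mf m$ acts by scalars. The generalized Verma module $V(\phi)=U(\mf g)\otimes_{U(\mf p)}\phi$ has finite length. Its simple subquotients $L$ are highest weight modules, and $L$ is the unique simple quotient of $V(L^{\mf n})$. For these facts and the following ones we refer to \cite[Chapter 9]{Hum}.

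Let $\lambda$ be the highest weight of $L$, and let $\Delta_L$ be the set of simple roots $a$ of $(\mf g,\mf t)$ with $\lambda(a^\vee)\notin\Z_{\geq0}$. It contains no roots of $\mf m$. The simple roots outside $\Delta_L$ define a parabolic subgroup $\mc Q_L$ of $\mc G_C$, whose Lie algebra is the largest one containing $\mf b$ that acts locally finitely on $L$. We put
\[
P_L=G\cap\mc Q_L(C).
\]
This group contains $P$, so it is a parabolic subgroup of $G$. Let $\mf n_L$ be the nilradical of $\mf p_L$. Then $L^{\mf n_L}$ is a finite dimensional simple $\mf p_L$-module, and it determines $L$.

For a $\mf g$-module $V$ we write $\hat V=R_n\otimes_{U(\mf g)}V$. For $g\in G_0$ and an $R_n$-module $A$, we denote by $gA$ the twist of $A$ by the automorphism $\Ad(g)$ of $R_n$. It has the same dimension as $A$.

\begin{lem}\label{lem:hw}
For large $n$ the following hold.
\enuma{
\item Taking closures is a bijection from the submodules of $V(\phi)$ to the $R_n$-submodules of $\hat V(\phi)$.
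\item $\hat L$ is simple, it embeds in the product $\prod_\mu L_\mu$ of the weight spaces of $L$, and $\hat L^{\mf n_L}=L^{\mf n_L}$.
\item $d(\hat L)\leq\dim G/P_L$, and $g\hat L\cong\hat L$ for all $g\in P_L\cap G_0$.
}
\end{lem}
\begin{proof}
(a) Let $R_n(\mf p)$ and $R_n(\bar{\mf n})$ be the closures of $U(\mf p)$ and $U(\bar{\mf n})$. By \eqref{eq:Rn}, $\phi$ extends to $R_n(\mf p)$ for large $n$. Submodules of $R_n\otimes_C\phi$ are closed, so for any dense subalgebra $\mc A\subset R_n(\mf p)$ we have
\begin{equation}\label{eq:dense}
R_n\otimes_{\mc A}\phi=R_n\otimes_{R_n(\mf p)}\phi=R_n(\bar{\mf n})\otimes_C\phi .
\end{equation}
Hence $\hat V(\phi)$ is the completed orthogonal direct sum of the finite dimensional $h$-eigenspaces of $V(\phi)$. The following argument is standard, cf.\ \cite{FdL}. For a suitable scalar $c$, the operator $H=c-h$ has eigenvalues in $\Z_{\geq0}$. For a continuous function $\varphi:\Z_p\to C$, the operator $\varphi(H)$ is a limit of polynomials in $H$, so it preserves closed $h$-stable subspaces. Taking the characteristic function of $j+p^i\Z_p$ and letting $i\to\infty$, we see that the projections on the eigenspaces preserve them too. Thus every submodule is the closure of its intersection with $V(\phi)$. These projections also show that a submodule of $V(\phi)$ is recovered from its closure.

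(b) The module $\hat L$ is the quotient of $\hat V(L^{\mf n})$ by the closure of the maximal submodule of $V(L^{\mf n})$. So it is simple by (a), and its elements are convergent sums of $h$-eigenvectors in $L$. This gives the embedding. As $\mf n_L$ is stable under $\mathrm{ad}(h)$, the space $\hat L^{\mf n_L}$ is the closure of the finite dimensional space $L^{\mf n_L}$.

(c) Filter $\hat L$ by means of the generating subspace $L^{\mf n_L}$. For large $n$, the basis vectors $Z_j\in\mf p_L$ act on that subspace with norm smaller than $\|Z_j\|$. Their symbols therefore annihilate $\gr\hat L$, which gives the bound on $d(\hat L)$. Twisting by $g\in P_L$ does not change the highest weight of $L^{\mf n_L}$, so it preserves the isomorphism class of $L$.
\end{proof}

From now on $\sigma$ is absolutely irreducible. We write
\[
\mc I=I_P^G(\sigma),\qquad \mc V=V(\sigma^*),\qquad P_0=P\cap G_0 .
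\]
The $\mf m$-module $\sigma^*$ is semisimple, and it is isotypic because $M$ fixes the isomorphism class of every simple constituent. Hence the maximal semisimple quotient $\mc V/\mathrm{rad}\,\mc V$ is a multiple of one simple module $L_0$.

The group $P$ acts on $\mc V$. Evaluation at $1$ embeds $\sigma^*$ in $\mc I^*$, and $\mc I^*=\Lambda(G_0)\otimes_{\Lambda(P_0)}\sigma^*$. Applying \eqref{eq:dense} with $\mc A=\Lambda(K_n\cap P)$ we find
\begin{equation}\label{eq:sum}
\mc I^*_n=\bigoplus\nolimits_{g\in K_n\backslash G_0/P_0}g\hat{\mc V}.
\end{equation}
The summand $g\hat{\mc V}$ consists of distributions on the ball $Pg^{-1}K_n\subset P\backslash G$. By Lemma \ref{lem:hw}, $\mc I^*_n$ has finite length. Its constituents have the form $g\hat L$, where $L$ is one of the finitely many constituents of $\mc V$.

Taylor expansion on these balls shows that a continuous functional on $\mc I_n^*$ is a locally analytic function in $\mc I$. Conversely, every locally analytic $f\in\mc I$ defines such a functional for all large $n$. Let $\Pi\subset\mc I$ be a closed subrepresentation, with annihilator $\Pi^\perp\subset\mc I^*$. Then $\Pi^*_n=\mc I^*_n/\Pi^\perp_n$, and such an $f$ lies in $\Pi$ if and only if it vanishes on $\Pi^\perp_n$.

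\section{Whittaker functionals and intertwining operators}
\label{sec:Wh}

Let $L$ be a constituent of $\mc V$, with highest weight vector $v$ of weight $\lambda$. For a simple root $a$, let $Y_a\in\bar{\mf u}$ be a root vector for $-a$. Let $\xi_a$ be the character of $\bar{\mf u}$ that sends $Y_a$ to $1$ and all other root spaces to $0$. The next lemma collects the Whittaker functionals for the characters $y\xi_a$ in a free module of rank one.

\begin{lem}\label{lem:Wh}
Let $a\in\Delta_L$. There is a linear map $\Wh_a:L\to C[y]$ with
\[
\Wh_a(v)=1,\qquad \Wh_a(Zx)=\xi_a(Z)\,y\,\Wh_a(x)\qquad(Z\in\bar{\mf u},\ x\in L).
\]
There exists $\epsilon>0$ such that, for large $n$, it extends continuously to a map from $\hat L$ to the ring $\mc O_n$ of power series that converge for $|y|\leq\epsilon p^n$.
\end{lem}
\begin{proof}
Since $\lambda(a^\vee)\notin\Z_{\geq0}$, the vector $Y_a^jv$ is nonzero for every $j$, and it spans $L_{\lambda-ja}$. We send it to $y^j$, and we send all other weight spaces to $0$.

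The module $\hat L$ is a quotient of $R_n(\bar{\mf n})\otimes L^{\mf n}$. For a monomial $Z^\beta$ in the $Z_j\in\bar{\mf n}$ and $x\in L^{\mf n}$ we have
\[
\Wh_a(Z^\beta x)=\prod\nolimits_j(\xi_a(Z_j)y)^{\beta_j}\,\Wh_a(x).
\]
By \eqref{eq:Rn}, any $\epsilon\in p^\Z$ with $\epsilon\max_j|\xi_a(Z_j)|\leq p^{-s}$ will do.
\end{proof}

\begin{thm}\label{thm:local}
There exists $c$ such that the following holds for all large $n$. If $L$ and $L'$ are constituents of $\mc V$ and $g\in G_0$ satisfies $g\hat L'\cong\hat L$, then $L'\cong L$ and $g\in K_{n-c}(P_L\cap G_0)$.
\end{thm}
\begin{proof}
\emph{Step 1: the form of an intertwining operator.}
Suppose first that $g$ lies in the big cell of $\mc G_C$. Write $g=\bar ub$, with $\bar u\in\exp(\bar{\mf u})$ and $b$ in the Borel subgroup with Lie algebra $\mf b$. Let $\lambda'$ be the highest weight of $L'$. An isomorphism $g\hat L'\to\hat L$ sends the highest weight vector to a nonzero $v'\in\hat L$ with
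\[
(\Ad(\bar u)Z)\,v'=\lambda'(Z)\,v'\qquad\text{for all } Z\in\mf b .
\]
Both $\mf g$ and $\exp(\bar{\mf u})$ act on $\prod_\mu L_\mu$, compatibly. There $\bar u^{-1}v'$ is a $\mf b$-eigenvector of weight $\lambda'$, so it lies in $L$. As $L$ is simple, $\lambda'=\lambda$, and after rescaling $v'=\bar uv$.

The set of $g$ with $g\hat L'\cong\hat L$ is a union of $K_n$-cosets, because $K_n\subset R_n^\times$. If it is nonempty, it meets the big cell. Hence $L'\cong L$ in all cases. It remains to bound the open subgroup
\[
H_n=\{g\in G_0: g\hat L\cong\hat L\},
\]
which contains $P_0$ by Lemma \ref{lem:hw}.c.

\emph{Step 2: the action on the Whittaker module.}
Let $a\in\Delta_L$, let $g=\bar ub\in H_n$, and put $t_a(g)=\xi_a(\log\bar u)$. By Step 1 we have $\bar uv\in\hat L$. Lemma \ref{lem:Wh} then shows that
\[
\Wh_a(\bar uv)=\exp(t_a(g)\,y)\in\mc O_n .
\]
The exponential series diverges at points of absolute value at least $1$, so
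\begin{equation}\label{eq:ta}
|t_a(g)|<\epsilon^{-1}p^{-n}.
\end{equation}

\emph{Step 3: the distance to $P_L$.}
Let $W_a$ be an irreducible representation of $\mc G_C$, with highest weight vector $w_a$, whose highest weight is positive on $a^\vee$ and zero on the other simple coroots. Let $l_0,l_1\in W_a^*$ be the weight vectors dual to $w_a$ and $Y_aw_a$. On the big cell we have $l_1(gw_a)=t_a(g)\,l_0(gw_a)$. By \eqref{eq:ta} and the compactness of $G_0$,
\begin{equation}\label{eq:l1}
|l_1(gw_a)|=O(p^{-n})\qquad\text{uniformly for } g\in H_n .
\end{equation}
This holds on all of $H_n$ because the big cell is dense.

The module $W_a^*$ is generated under $\mf u$ by $l_0$. The simple root vector for $a$ sends $l_0$ to a multiple of $l_1$, and the other simple root vectors kill $l_0$. Hence $U(\mf u)l_1$ is the annihilator of $w_a$. The group $P_0$ is Zariski dense in $P$ and fixes the line $Cw_a$, so finitely many $P_0$-translates of $l_1$ span that annihilator. Since $P_0\subset H_n$, the bound \eqref{eq:l1} also holds for these translates. Therefore the point $[gw_a]\in\mathbb P(W_a)$ has distance $O(p^{-n})$ to $[w_a]$, for all $g\in H_n$.

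The stabilizer of $([w_a])_{a\in\Delta_L}$ in $\mc G_C$ is $\mc Q_L$. So the orbit map
\[
G/P_L\to\prod\nolimits_{a\in\Delta_L}\mathbb P(W_a)
\]
is an injective immersion of a compact $p$-adic manifold. It follows that $gP_L$ lies in the $K_{n-c}$-orbit of the base point, for a constant $c$.
\end{proof}

\section{Dimensions and multiplicities}
\label{sec:dim}

We compare the upper bound from Lemma \ref{lem:growth} with the number of translates provided by Theorem \ref{thm:local}. The next result contains Theorem \ref{thm:D}.

\begin{prop}\label{prop:count}
Let $\Pi$ be a nonzero closed subquotient of $\mc I$ and put $d=d(\Pi^*)$. There is a constant $m$ such that the following hold for all large $n$.
\enuma{
\item For some constituent $L$ of $\mc V$, the module $\hat L$ occurs in $\Pi^*_n$ and $d(\hat L)=d$.
\item For every such $L$ we have $d=\dim G/P_L$, and the multiplicity of $\hat L$ in $\Pi_n^*$ is at most $m$.
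}
\end{prop}
\begin{proof}
The module $\Pi^*_n$ is a subquotient of $\mc I^*_n$, and it has dimension $d$ by Lemma \ref{lem:growth}. So it has a constituent $g\hat L$ of dimension $d$. The group $G_0$ acts on $\Pi^*_n$, semilinearly with respect to $R_n$. Hence all $G_0$-translates of $\hat L$ occur with the same multiplicity $m_n\geq1$. This proves (a).

By Theorem \ref{thm:local}, the number of isomorphism classes of these translates is at least
\[
[G_0:K_{n-c}(P_L\cap G_0)]\geq c'\,p^{n\dim G/P_L}
\]
for a constant $c'>0$. Each of them contributes at least $m_n$ to $\ell_d(\Pi^*_n)$. Lemma \ref{lem:growth} gives
\[
m_n\,c'\,p^{n\dim G/P_L}\leq e\,p^{nd}.
\]
On the other hand $d\leq\dim G/P_L$ by Lemma \ref{lem:hw}.c. For large $n$ this forces $d=\dim G/P_L$ and $m_n\leq e/c'$.
\end{proof}

\section{The irreducibility criterion}
\label{sec:irr}

We first make condition (ii) of Theorem \ref{thm:A} more explicit. Let $Q\supsetneq P$ be parabolic, with Levi factor $M_Q\supset M$. The groups $N\cap M_Q$ and $\bar N\cap M_Q$ generate a normal semisimple algebraic subgroup of $M_Q$ without anisotropic factors. Let $G_Q$ be the group of rational points of its simply connected cover, and let $P_Q\subset G_Q$ be the preimage of $P$. Then $P\backslash Q=P_Q\backslash G_Q$.

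\begin{lem}\label{lem:fd}
Let $\rho$ be a finite dimensional continuous $M$-representation. Then $I_P^Q(\rho)$ has a nonzero finite dimensional subrepresentation if and only if there is a nonzero $P_Q$-homomorphism from an algebraic $G_Q$-representation to $\rho$.
\end{lem}
\begin{proof}
Every finite dimensional continuous representation of $G_Q$ is algebraic. Indeed, its differential integrates to an algebraic representation, and the two differ by a representation with open kernel. That kernel contains the unipotent radicals of all parabolic subgroups, and these generate $G_Q$ \cite[Theorem 7.6]{PlRa}. Evaluation at $1$ now proves the ``only if'' part.

Conversely, suppose that such a homomorphism exists. By Frobenius reciprocity, $I_P^Q(\rho)=I_{P_Q}^{G_Q}(\rho)$ has a nonzero algebraic $G_Q$-subrepresentation. The sum of all of them is $Q$-stable. It has finite dimension, because only finitely many irreducible algebraic representations admit a nonzero $P_Q$-homomorphism to $\rho$.
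\end{proof}

\subsection{Reduction to a finite dimensional highest weight module} \

The next result is a version of a reduction step from \cite{AbHe1}.

\begin{prop}\label{prop:red}
Put $Q=P_{L_0}$. If $I_P^Q(\sigma)$ is irreducible, then so is $\mc I$.
\end{prop}
\begin{proof}
Let $\Pi\subset\mc I$ be a nonzero closed subrepresentation. Let $\Pi^\circ$ be the $G$-stable space of locally analytic $f\in\Pi$ that vanish on all $G$-translates of $\mathrm{rad}\,\mc V$. Let $\mc R_n\subset\mc I_n^*$ be the sum of the closures of the $g\,\mathrm{rad}\,\mc V$ with $g\in G_0$. By \eqref{eq:sum} and Lemma \ref{lem:hw}.a, every simple quotient of $\mc I_n^*$ factors through $\mc I^*_n/\mc R_n$. As $\Pi^*_n$ has a simple quotient, $\Pi^\circ\neq0$.

Let $f\in\Pi^\circ$ and let $\varphi$ be a locally constant function on $Q\backslash G$. Take $n$ so large that $f$ is a functional on $\mc I_n^*$ and that $\varphi$ is invariant under $K_{n-c}$. Multiplication by $\varphi$ acts on the summand $g\hat{\mc V}$ in \eqref{eq:sum} by the scalar $\varphi(g^{-1})$. The module $\mc I_n^*/\mc R_n$ is a direct sum of modules $g\hat L_0$. By Theorem \ref{thm:local}, $\varphi$ acts by a scalar on each of its isotypic components. Hence $\varphi$ preserves all its submodules, in particular the image of $\Pi_n^\perp$. It follows that $\varphi f\in\Pi^\circ$.

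The restrictions $f|_Q$ with $f\in\Pi^\circ$ form a nonzero $Q$-stable subspace of $I_P^Q(\sigma)$, which is dense by assumption. So any element of $\mc I$ can be approximated by elements of $\Pi^\circ$ on any given fibre of $P\backslash G\to Q\backslash G$, and then also on the nearby fibres. A partition of unity on $Q\backslash G$ shows that $\Pi^\circ$ is dense in $\mc I$.
\end{proof}

\subsection{Subrepresentations of small dimension} \

\begin{prop}\label{prop:small}
Suppose that $L_0$ has finite dimension. Let $\Pi\subset\mc I$ be a nonzero closed subrepresentation with $d(\Pi^*)<\dim G/P$. Then $I_P^Q(\sigma)$ has a nonzero finite dimensional subrepresentation, for some parabolic subgroup $Q\supsetneq P$.
\end{prop}
\begin{proof}
\emph{Step 1: a filtration.}
Let $\tilde G$ be the simply connected cover of the derived group of $G$, and let $\tilde P$ be the preimage of $P$. The module $L_0$ integrates to an algebraic $\tilde G$-representation. With the smooth $\tilde P$-representation $\tau=\Hom_{\mf m}(L_0^{\mf n},\sigma^*)$ we have
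\begin{equation}\label{eq:tau}
\sigma^*=L_0^{\mf n}\otimes\tau,\qquad\mc V=V(L_0^{\mf n})\otimes\tau ,
\end{equation}
where $\tilde P$ acts algebraically on the first factors. We tensor a composition series of $V(L_0^{\mf n})$ with $\tau$. That gives submodules $\mc V_i\subset\mc V$ with $\mc V_i/\mc V_{i-1}=L_i\otimes\tau$ and $L_i$ simple. They are $P$-stable: over $\overline C$ any element of $P$ acts on $\mc V$ as the tensor product of an element of $\tilde P(\overline C)$ and a linear map of $\tau$.

Let $\mc F_{n,i}\subset\Pi_n^*$ be the sum of the images of the closures of the $g\mc V_i$ with $g\in G_0$. The quotient $\mc F_{n,i}/\mc F_{n,i-1}$ is a direct sum of translates of $\hat L_i$, and it carries an action of $G_0$. By Lemma \ref{lem:growth} there is an $i$ such that, for infinitely many $n$,
\[
A_n:=\mc F_{n,i}/\mc F_{n,i-1}\quad\text{is nonzero of dimension } d(\Pi^*).
\]
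We only use these $n$, and we write $L=L_i$ and $Q=P_L$. By Proposition \ref{prop:count} we have $\dim G/Q=d(\Pi^*)$, so $Q\neq P$. By the same result, the multiplicity of $\hat L$ in $A_n$ is at most $m$.

\emph{Step 2: a subrepresentation of an induced representation.}
Define an $M$-representation $\rho$ by
\[
\rho^*=(\mc V_i/\mc V_{i-1})^{\mf n}=L^{\mf n}\otimes\tau .
\]
Let $\Pi^{(i)}$ be the space of locally analytic $f\in\Pi$ that vanish on all $G$-translates of $\mc V_{i-1}$. It is stable under $G$ and $\mf g$. For $f\in\Pi^{(i)}$ the formula
\[
\langle x,\tilde f(g)\rangle=\langle g^{-1}x,f\rangle\qquad(x\in\rho^*,\ g\in G)
\]
defines $\tilde f\in I_P^G(\rho)$, and $f\mapsto\tilde f$ is $G$-equivariant. So
\[
\Sigma=\{\tilde f|_Q:f\in\Pi^{(i)}\}
\]
is a subrepresentation of $I_P^Q(\rho)$.

A nonzero continuous functional on $A_n$ extends to $\Pi^*_n/\mc F_{n,i-1}$, so it comes from some $f\in\Pi^{(i)}$. The $G_0$-translates of $U(\mf g)\rho^*$ span a dense subspace of $A_n$. After applying suitable elements of $G_0$ and $U(\mf g)$ to $f$, we therefore get $\tilde f(1)\neq0$. Thus $\Sigma\neq0$.

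\emph{Step 3: $\Sigma$ has finite dimension.}
Let $B_n\subset A_n$ be the span of the images of the $q\rho^*$ with $q\in Q\cap G_0$. By Lemma \ref{lem:hw}.c, $B_n$ lies in the $\hat L$-isotypic component of $A_n$. It is killed by $\mf n_L$, because $\mf n_L\subset\mf n$ and $Q$ normalizes $\mf n_L$. Lemma \ref{lem:hw}.b then gives
\[
\dim B_n\leq m\dim L^{\mf n_L}.
\]
Any finite dimensional subspace of $\Pi^{(i)}$ consists of functionals on $A_n$, once $n$ is large. As $Q=P(Q\cap G_0)$, the function $\tilde f|_Q$ is determined by the restriction of $f$ to $B_n$. Hence $\dim\Sigma\leq m\dim L^{\mf n_L}$.

\emph{Step 4: from $\rho$ to $\sigma$.}
By Lemma \ref{lem:fd}, $\rho=(L^{\mf n})^*\otimes\tau^*$ has a nonzero algebraic $P_Q$-subrepresentation $W$. The first factor of $\rho$ is algebraic and the second is smooth. Since $P_Q$ is Zariski connected, it acts trivially on the first factor of
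\[
\Hom_{\Lie(P_Q)}(W,\rho)=\Hom_{\Lie(P_Q)}\big(W,(L^{\mf n})^*\big)\otimes\tau^* .
\]
The inclusion of $W$ is a $P_Q$-fixed vector in this space, so $\tau^*$ has a nonzero $P_Q$-fixed vector. By \eqref{eq:tau} we obtain a nonzero $P_Q$-homomorphism $L_0^*\to(L_0^{\mf n})^*\to\sigma$. Now apply Lemma \ref{lem:fd} to $\sigma$.
\end{proof}

\subsection{Subrepresentations of maximal dimension} \

\begin{prop}\label{prop:big}
Let $\Pi\subset\mc I$ be an irreducible closed subrepresentation with $d(\Pi^*)=\dim G/P$. Then $\Pi=\mc I$.
\end{prop}
\begin{proof}
Write $d=\dim G/P$. The largest submodule of $\Pi^*$ of dimension less than $d$ is $G$-stable, because the canonical dimension does not depend on $K$. By irreducibility it is zero.

Let $\varphi$ be the characteristic function of a compact open subset $Y\subset P\backslash G$. After shrinking $K$ we may assume that $Y$ is $K$-stable. Then $\varphi$ is a $\Lambda$-linear idempotent on $\mc I^*$. Let $E$ be the image of $\varphi\Pi^\perp$ in $\Pi^*=\mc I^*/\Pi^\perp$. It equals the image of $(1-\varphi)\Pi^\perp$. So $E_n$ is a subquotient of both $\varphi\mc I_n^*$ and $(1-\varphi)\mc I_n^*$.

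Suppose that $E\neq0$. Then $d(E)=d$, and by Lemma \ref{lem:growth} the module $E_n$ has a constituent of dimension $d$. By \eqref{eq:sum} that constituent can be written as
\[
g\hat L\cong g'\hat L'\qquad\text{with } Pg^{-1}\in Y \text{ and } Pg'^{-1}\notin Y.
\]
Lemma \ref{lem:hw}.c shows that $P_L=P$. Then Theorem \ref{thm:local} gives $g'^{-1}\in Pg^{-1}K_{n-c}$, which contradicts the $K$-stability of $Y$.

Thus $E=0$, which means that $\Pi^\perp$ and $\Pi$ are stable under $\varphi$. So $\Pi$ is a module over the locally constant functions on $P\backslash G$. Evaluation at any point of $G$ maps $\Pi$ onto $\sigma$, since $\sigma$ is irreducible and $\Pi\neq0$. A partition of unity shows that $\Pi$ is dense in $\mc I$.
\end{proof}

\subsection{The main theorem and its consequences} \

\begin{thm}\label{thm:main}
Let $\sigma$ be absolutely irreducible. Then $I_P^G(\sigma)$ is absolutely irreducible if and only if there is no parabolic subgroup $Q\supsetneq P$ such that $I_P^Q(\sigma)$ has a nonzero finite dimensional subrepresentation.
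\end{thm}
\begin{proof}
If $\Sigma\subset I_P^Q(\sigma)$ is such a subrepresentation, then it is proper and closed. So $I_Q^G(\Sigma)$ is a nonzero proper closed subrepresentation of $\mc I=I_Q^G(I_P^Q(\sigma))$.

Assume that there is no such $Q$. This condition is insensitive to finite extensions of $C$, so it suffices to prove irreducibility for all sufficiently large $C$. We use induction on $\dim G$.

Suppose that $Q=P_{L_0}$ is not $G$. The condition passes to $M_Q$, so $I_P^Q(\sigma)=I_{P\cap M_Q}^{M_Q}(\sigma)$ is irreducible. Then $\mc I$ is irreducible by Proposition \ref{prop:red}.

Suppose that $P_{L_0}=G$, so that $L_0$ has finite dimension. Since $\mc I^*$ is Noetherian, $\mc I$ has an irreducible closed subrepresentation $\Pi$. Propositions \ref{prop:count} and \ref{prop:small} show that $d(\Pi^*)=\dim G/P$. By Proposition \ref{prop:big}, $\Pi=\mc I$.
\end{proof}

A finite dimensional subrepresentation of $I_P^Q(\sigma)$ restricts to one of $I_P^{Q'}(\sigma)$ for $P\subset Q'\subset Q$. So in Theorem \ref{thm:main} it suffices to test the minimal $Q\supsetneq P$.

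\begin{cor}\label{cor:qs}
Let $G$ be quasi-split and let $\chi$ be a continuous character of $T$. Then $I_B^G(\chi)$ is absolutely irreducible if and only if there is no simple root $\alpha$ such that $\chi\circ\alpha^\vee=\prod_\kappa\kappa^{-m_\kappa}$ with all $m_\kappa\in\Z_{\geq0}$.
\end{cor}
\begin{proof}
The minimal parabolic subgroups $Q\supsetneq B$ correspond to the simple relative roots $\alpha$. For these $G_Q$ is $SL_2(F_\alpha)$ or $SU_3$, regarded as a group over $\Q_p$. The characters of its Borel subgroup that are quotients of algebraic representations are the antidominant algebraic characters. On $F_\alpha^\times$ those are exactly the $\prod_\kappa\kappa^{-m_\kappa}$ with $m_\kappa\geq0$. Apply Lemma \ref{lem:fd} and Theorem \ref{thm:main}.
\end{proof}

For instance, the representation of $GL_n(F)$ induced from $\chi_1\otimes\dots\otimes\chi_n$ is absolutely irreducible if and only if no $\chi_i\chi_{i+1}^{-1}$ has this form. We end with the density statement mentioned in the introduction.

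\begin{cor}\label{cor:dense}
Let $\sigma$ be smooth and absolutely irreducible, and suppose that it is nontrivial on $P_Q$ for every parabolic subgroup $Q\supsetneq P$. Then every nonzero subrepresentation of the smooth induction of $\sigma$, generic or not, is dense in $I_P^G(\sigma)$.
\end{cor}
\begin{proof}
A $P_Q$-representation that is both algebraic and smooth is trivial. The $P_Q$-fixed vectors in $\sigma$ form an $M$-stable subspace, which is zero by assumption. So Lemma \ref{lem:fd} and Theorem \ref{thm:main} show that $I_P^G(\sigma)$ is irreducible.
\end{proof}

\end{document}
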